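# Near-Maximum Circuit Lower Bounds for Arthur–Merlin Time $2^{O(n)}$ with Short Advice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\epsilon>0$, the class $(\mathsf{AME}\cap\mathsf{coAME})/2^{\epsilon n}$ requires circuits of size $2^n/n$. Here $\mathsf{AME}$ is Arthur–Merlin time $2^{O(n)}$. The previous near-maximum lower bound for Arthur–Merlin protocols, due to Chen, Li, and Liang (2025), takes time $2^{\mathrm{poly}(n)}$. More generally, we give polynomial-time single-valued protocols with short advice that construct elements of dense $\mathsf{coAM}$ properties at infinitely many lengths.

The main tool is a hardness versus randomness argument that avoids the quasipolynomial overhead of Shaltiel and Umans (2009). It also yields a gap theorem at polynomial time: either $\mathsf{EXP}\subseteq\mathsf{AM}/n^\epsilon$ for every $\epsilon>0$, or $\mathsf{AM}\cap\mathsf{coAM}$ has subexponential nondeterministic simulations at infinitely many lengths. A quantum version gives an $\Omega(2^n/n)$ lower bound against quantum circuits with quantum advice.

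## 1 Introduction

Almost every Boolean function requires circuits of size $2^n/n$, but few complexity classes are known to contain such a function. Merlin–Arthur exponential time is only known to require roughly half-exponential size [BFT98, MVW99]. Chen, Li, and Liang [CLL25] reached $2^n/n$ for Arthur–Merlin protocols with advice. Their protocol takes time quasipolynomial in the length of the truth table. This left open whether the same lower bound holds at the $2^{O(n)}$ time scale, where the truth table must be produced in polynomial time. We show that it does.

We make two contributions.

1. **Circuit Lower Bounds.** We prove near-maximum lower bounds for classical and quantum Arthur–Merlin protocols with time $2^{O(n)}$ and $2^{\epsilon n}$ bits of advice.
2. **Low-End Derandomization.** We derandomize $\mathsf{AM}$ from the assumption that $\mathsf{EXP}$ is hard for *polynomial-time* protocols with $n^\epsilon$ bits of advice.

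### 1.1 Hardness versus Randomness for AM

Impagliazzo and Wigderson [IW01] derived a weak derandomization of $\mathsf{BPP}$ from $\mathsf{EXP}\ne\mathsf{BPP}$. Gutfreund, Shaltiel, and Ta-Shma [GST03] proved an analogue for $\mathsf{AM}$ under exponential hardness, using the generator of Miltersen and Vinodchandran [MV05]. Shaltiel and Umans [SU09] weakened the required hardness to quasipolynomial. Their reconstruction has superpolynomial overhead, which carries over to the instance-wise tradeoffs of van Melkebeek and Sdroievski [vMS23] and to [CLL25].

The difficulty is soundness. When a generator fails, the underlying function has a small nondeterministic circuit. However, a dishonest Merlin may supply a circuit that lets him prove both values on the same input.

### 1.2 Our Techniques

The proof has three parts.

1. **Martingale Evaluator.** Arthur evaluates a polynomial by having Merlin predict a bit of a Nisan–Wigderson string. Merlin must prove that, on average, his prediction nearly doubles a cover martingale in the sense of Hitchcock, Sekoni, and Shafei [HSS25]. At most one prediction can nearly double it. The evaluator needs a table of correct values and logarithmic advice.
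2. **Round Collapse.** Using one evaluator for each level of a downward self-reduction would take too much advice. We instead turn the honest prover's messages into maps that stretch their input slightly. If a distinguisher detects all these maps, then many rounds of interaction collapse to three.
3. **Shrinking the Distinguisher.** If some map is not detected, we compose the distinguisher with it. This shortens the distinguisher's input by a noticeable fraction, so it cannot happen often. Only these steps need an evaluator.

Several ingredients come from earlier work.

- Building evaluators along a self-reduction is from [IW01, TV07].
- Using an average as advice to keep a prover honest is due to Feigenbaum and Fortnow [FF93]; see also [BT06, HMX10].
- Error reduction to make a nondeterministic set very small is from [MV05].
- Counting the extensions of a prefix was used for circuit lower bounds in [AGHK11].
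- Round reduction by repetition and sampling appears in [BM88, BR94], and by derandomization in [CRT25].
- The outer case analysis on a $\mathsf{PSPACE}$ computation follows [HLR23, CLL25].

### 1.3 Our Results

The following table compares lower bounds of size $\Omega(2^n/n)$.

| Class | Time | Advice | Circuits | Reference |
|---|---|---|---|---|
| $\mathsf{S_2E}$ | $2^{O(n)}$ | none | classical | [CHR24, Li24] |
| $\mathsf{E}^{\mathsf{prMA}}$ | $2^{O(n)}$ | 1 bit | classical | [RW26] |
| $\mathsf{AMEXP}\cap\mathsf{coAMEXP}$ | $2^{\mathrm{poly}(n)}$ | $2^{n^\epsilon}$ | classical | [CLL25] |
| $\mathsf{AME}\cap\mathsf{coAME}$ | $2^{O(n)}$ | $2^{\epsilon n}$ | classical | Theorem 6.3 |
| $\mathsf{QAME}\cap\mathsf{coQAME}$ | $2^{O(n)}$ | $2^{\epsilon n}$ | quantum, with quantum advice | Theorem 6.4 |

The first two classes contain $\mathsf{E}^{\mathsf{NP}}$ and are not known to lie in $\mathsf{AME}$. Relative to [CLL25], we use less time and more advice. Our hard lengths are also frequent: there is one in every interval $[k,Ck]$ with $k$ large.

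Theorem 6.5 is the gap theorem. It assumes hardness against $\mathsf{AM}/n^\epsilon$. We do not obtain derandomization from $\mathsf{EXP}\neq\mathsf{AM}$ alone.

### 1.4 Organization

Section 2 collects standard tools. Sections 3 and 4 construct the evaluator and the round collapse, and Section 5 combines them. The applications are in Section 6, and Section 7 lists open questions.

## 2 Preliminaries

Logarithms are base 2. The parameter $\ell$ is a sufficiently large power of two, and $\mathbb F=\mathrm{GF}(2^\ell)$. In the constructions, *polynomial* means $\ell^{O(1)}$, *efficient* means uniform polynomial time, and *negligible* means $2^{-\Omega(\ell)}$.

### 2.1 Tests and Protocols

**Definition (Test).** Let $V(y,r,w)$ be a verifier running in time polynomial in $|y|$. Its *test* is the function
$$v(y)=\mathbb E_r\max_w\Pr[V(y,r,w)\text{ accepts}].$$
The test is *classical* if $V$ is deterministic. It is *quantum* if $V$ is a quantum algorithm and $w$ is a quantum state. It is *thin* if its average on $\{0,1\}^M$ is at most $1/3$ for all large powers of two $M$. A string $y$ *escapes* $v$ if $v(y)<2/3$.

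A *protocol* has public coins and a constant number of rounds. When the test under discussion is quantum, Merlin's last message and Arthur's final decision may be quantum. Such protocols collapse to $\mathsf{AM}$ [BM88] or $\mathsf{QAM}$ [KLN19], respectively, with polynomial overhead. These collapses hold for promise problems, and hence with advice.

We require bounded error only under the correct advice. A language is in $(\mathsf{AME}\cap\mathsf{coAME})/a(n)$ if it and its complement have $2^{O(n)}$-time protocols sharing $a(n)$ bits of advice. The quantum class is defined in the same way, with classical advice.

A protocol *constructs* $y$ if some Merlin makes Arthur output $y$ with probability at least $2/3$, and no Merlin makes him output a different string with probability more than $1/3$. Arthur may reject instead of giving an output. This is the single-valued notion used in [CLL25, GHLLO26], with two-sided error.

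Protocols run in parallel with independent coins keep their individual error bounds. We always postpone calls to $V$ to the last round.

**Lemma 2.1 (Lower Bound Protocols).** Let $\zeta$ be inverse polynomial. The following tasks have efficient protocols with negligible error.

1. Given a list of strings and a threshold $\theta$, accept if the average of $v$ on the list is at least $\theta$, and reject if it is at most $\theta-\zeta$.
2. Suppose $S\subseteq S'$, and an efficient protocol accepts members of $S$ and rejects nonmembers of $S'$. Given $c\ge1$, accept if $|S|\ge c$, and reject if $|S'|<2^{-\zeta}c$.

*Proof.* For part 1, run $V$ polynomially many times on each string and compare the accepting fraction with $\theta-\zeta/2$. Once the coins are fixed, each run accepts with probability at most its maximum over witnesses, even conditioned on earlier outcomes. The Hoeffding–Azuma inequality gives the error bound.

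Part 2 is the Goldwasser–Sipser protocol [GS86], applied to a Cartesian power of order $O(1/\zeta)$ and repeated in parallel. ∎

### 2.2 Pseudorandomness

**Theorem 2.2** (Guruswami, Umans, and Vadhan [GUV09]). Let $t\ge\ell$, let $\Lambda\ge2t$ be polynomial, and let $\zeta$ be inverse polynomial. There is an efficient strong extractor
$$\mathrm{Ext}:\{0,1\}^\Lambda\times U\to\{0,1\}^t,\qquad U=\{0,1\}^{O(\log\ell)},$$
for min-entropy $2t$ with error $\zeta$.

Consequently, for every $\psi:U\times\{0,1\}^t\to[0,1]$,
$$\bigl|\{z:\ \mathbb E_u\,\psi(u,\mathrm{Ext}(z,u))>\mathbb E\psi+\zeta\}\bigr|<2^{2t}.\tag{2.1}$$
Otherwise the uniform distribution on this set would contradict the theorem.

**Theorem 2.3** (Nisan and Wigderson [NW94]). For $2\le\Lambda\le2^\nu$, one can construct sets $I_1,\dots,I_\Lambda\subseteq[O(\nu^2)]$ of size $\nu$, with pairwise intersections of size at most $\log\Lambda$, in time $\mathrm{poly}(\Lambda,\nu)$.

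**Lemma 2.4 (Tuple Averages).** Let $X_1,\dots,X_K$ be independent and identically distributed, and let $\psi$ be a $[0,1]$-valued function of $B\le K$ arguments. The average of $\psi(X_{b_1},\dots,X_{b_B})$ over $[K]^B$ is within $B^2/K+\zeta$ of $\mathbb E\psi(X_1,\dots,X_B)$, except with probability $2\exp(-2\zeta^2K/B^2)$.

*Proof.* At most a $B^2/K$ fraction of the tuples repeat an index. Changing one $X_b$ changes the average by at most $B/K$. Apply McDiarmid's inequality. ∎

### 2.3 Arithmetization

We use the following form of the arithmetization of $\mathsf{PSPACE}$ [Sha92, TV07].

**Lemma 2.5 (Polynomial Tower).** For every $L\in\mathsf{PSPACE}$ there is $k\geq1$ with the following property. For large $n$ and $\ell\ge n^k$, there are polynomial maps $F_0,\dots,F_\ell:\mathbb F^\ell\to\mathbb F^{\ell+1}$ of degree at most $\ell$ such that:

1. $F_0$ is efficiently computable.
2. $F_{i-1}(x)$ is obtained from $F_i(x)$ by zeroing one coordinate.
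3. $F_i(x)$ is efficiently computable from the values of $F_{i-1}$ at three points, which are efficiently computable from $i$ and $x$.
4. For each input of length $n$, its membership bit in $L$ is the last coordinate of $F_\ell$ at an efficiently computable point.

In particular, every $F_i$ is computable in time $2^{O(\ell)}$.

*Proof.* Take a deterministic machine for $L$ with $p$-bit configurations and a unique accepting configuration that steps to itself. Arithmetize a polynomial-size formula for its transition relation to get $T_0(a,b)$, of degree $D=\mathrm{poly}(n)$.

Given $T_j$, list the polynomial $T_j(a,c)T_j(c,b)$ and then the $p$ polynomials obtained by summing successively over the bits of $c$. Call the last one $T_{j+1}$. On Boolean inputs, $T_j(a,b)$ indicates whether $a$ reaches $b$ in exactly $2^j$ steps. Its degree in each of $a$ and $b$ is at most $D$, so all listed polynomials have degree at most $4D$.

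Let $f_0,f_1,\dots$ be the list from $T_0$ to $T_p$. Pad it with dummy variables and with copies of $T_p$. Each $f_i$ is computed from at most two values of $f_{i-1}$. Set $F_i=(f_0,\dots,f_i,0,\dots,0)$. ∎

## 3 The Martingale Evaluator

Fix a thin test $v$, a polynomially bounded power of two $M_0\ge\ell$, and any polynomial map $F:\mathbb F^\ell\to\mathbb F^{\ell+1}$ of degree at most $\ell$.

**Construction 3.1 (Generator).** Pad $F(x)$ to $2\ell^2$ bits, and let $\phi(x,e)$ be its $e$th bit. Thus $\phi$ has $\nu=O(\ell^2)$ input bits. Set
$$J=2\ell^2(\ell+1),\qquad \zeta=\frac1{8J},\qquad \Lambda=\frac{2M_0}{\zeta}.$$
Using Theorem 2.3, let $\mathrm{NW}(\sigma)=\phi(\sigma|_{I_1})\cdots\phi(\sigma|_{I_\Lambda})$. Let $\mathrm{Ext}$ have input length $\Lambda$, output length $M_0$, and error $1/12$. Define
$$\Gamma_F(\sigma,u)=\mathrm{Ext}(\mathrm{NW}(\sigma),u).$$
This map has $O(\ell^4)$ input bits and is efficient with oracle $F$.

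**Lemma 3.2 (Evaluator Lemma).** Suppose no output of $\Gamma_F$ escapes $v$. With $O(\log\ell)$ bits of advice, Arthur can perform a public random *setup* that selects polynomially many points of $\mathbb F^\ell$. Except with negligible probability, the setup is *good* in the following sense. Given the correct table of $F$ on the selected points, an efficient protocol verifies any statement $F(x)=\gamma$ with negligible error.

*Proof.* For $0\le j\le\Lambda$, define
$$S_j=\Bigl\{z\in\{0,1\}^\Lambda:\ \mathbb E_u\,v(\mathrm{Ext}(z,u))\ge\tfrac12+\tfrac{j}{6\Lambda}\Bigr\}.$$
These sets decrease with $j$. Since $v$ is thin, (2.1) gives $|S_0|<2^{2M_0}$. By hypothesis, every $\mathrm{NW}(\sigma)$ lies in $S_\Lambda$.

Let $c_j(w)$ be the number of strings in $S_j$ with prefix $w$. This is the numerator of the cover martingale $c_j(w)/2^{\Lambda-|w|}$ of [HSS25], and $c_j(w0)+c_j(w1)=c_j(w)$. Let $\alpha_j$ be the expected value of $\log c_j(w)$ when $w$ is the first $j$ bits of $\mathrm{NW}(\sigma)$.

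We have $\alpha_0\le2M_0$ and $\alpha_\Lambda=0$, so some $j$ satisfies $\alpha_{j-1}-\alpha_j\le\zeta$. The advice consists of this $j$ and a multiple $\alpha$ of $\zeta$ with $|\alpha-\alpha_{j-1}|\le\zeta$.

*Setup.* Write $\sigma=(\omega,\xi)$, where $\xi=\sigma|_{I_j}$. Let $w=w(\omega,\xi)$ be the first $j-1$ bits of $\mathrm{NW}(\sigma)$. Each of these bits depends on at most $\log\Lambda$ bits of $\xi$. For fixed $\omega$, a table of at most $\Lambda^2$ values of $F$ therefore determines $w$ for every $\xi$. Put
$$X=\log c_{j-1}(w),\qquad Y=\log c_j(w\,\phi(\xi)).$$
Both lie in $[0,2M_0]$, and their means are $\alpha_{j-1}$ and $\alpha_j$.

Arthur samples $K_0=\ell(2M_0/\zeta)^2$ independent strings $\omega$ and selects their table points. Call the setup good if the means of $X$ and $Y$ change by at most $\zeta$ when $\omega$ is drawn from this sample and $\xi$ remains uniform. By Hoeffding's inequality, the setup is good except with negligible probability.

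*Evaluation.* Arthur performs $K_0$ independent trials. In each trial he picks one of the sampled strings $\omega$ and a uniform direction $y\in\mathbb F^\ell$. The trial has $J$ queries $\xi=(x+\lambda y,e)$, where $\lambda$ ranges over $\ell+1$ fixed nonzero field elements and $e$ ranges over all bit positions.

For each query, Arthur computes $w$ from the table. Merlin sends a bit $b$, claimed to be $\phi(\xi)$, and an integer $\hat c\in[1,2^{2M_0}]$. Arthur makes three checks.

1. In every trial, interpolating the claimed values along the line gives $\gamma$ at $\lambda=0$.
2. The average of $\log\hat c$ over all queries is at least $\alpha-4\zeta$.
3. For every query, Merlin passes a protocol that accepts if $c_j(wb)\ge\hat c$ and rejects if $c_{j-1}(wb)<2^{-\zeta}\hat c$. Lemma 2.1 provides this protocol.

Use a bar for averages over all queries. Each point $x+\lambda y$ is uniform and the trials are independent. Hence, except with negligible probability,
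$$\bar X\le\alpha+3\zeta,\qquad \bar Y\ge\alpha-4\zeta.$$
If $F(x)=\gamma$, Merlin passes by sending the true bits and $\hat c=2^Y$.

For soundness, let $Z=\log c_{j-1}(wb)$. If Merlin passes checks 2 and 3, then $\bar Z\ge\alpha-5\zeta$, except with negligible probability. Every query satisfies $Y,Z\le X$. When $b\ne\phi(\xi)$, we also have $2^Y+2^Z\le2^X$, and so $Y+Z\le2X-2$. The fraction of wrong bits is therefore at most
$$\frac{2\bar X-\bar Y-\bar Z}{2}\le\frac{15\zeta}{2}<\frac1J.$$
Some trial has no wrong bit, so check 1 implies $F(x)=\gamma$. ∎

## 4 The Round Collapse Construction

### 4.1 States and Reductions

Fix a tower from Lemma 2.5 and a constant $\delta\in(0,1)$ with $1/\delta$ an integer. Set
$$H=3/\delta,\qquad R=\lceil\ell^{1/H}\rceil,\qquad q=3R,\qquad a_0=\ell^2.$$
For $1\le h\le H$, let $M_h$ be the least power of two that is at least $a_{h-1}^{4/\delta}$, and set
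$$K_h=M_h^5,\qquad \eta_h=\frac1{6M_h},\qquad a_h=5q\,a_{h-1}K_h.$$
Since $H$ is constant, $M_h$, $K_h$, and $a_h$ are polynomial.

**Definition (State).** A *state* specifies, for each $h\in[H]$, a length $m_h\le M_h$, a function $\tau_h:\{0,1\}^{m_h}\to[0,1]$, and a number $\theta_h\ge\mathbb E\tau_h$. The state is *long* if $m_h\ge a_{h-1}^3$ for every $h$.

Fix a long state for the rest of this section. Arthur will not evaluate the functions $\tau_h$ here. He only records statements about them, to be checked in Section 5.

**Definition (Claims and Obligations).** A *claim at level $i$* is a pair $(x,\gamma)$. It is *true* if $F_i(x)=\gamma$. An *obligation* is an index $h$ together with a circuit that samples a distribution $\mathcal D$ on $\{0,1\}^{m_h}$. The obligation is

- *met* if $\mathbb E_{\mathcal D}\tau_h\ge\theta_h+3\eta_h/4$, and
- *violated* if $\mathbb E_{\mathcal D}\tau_h\le\theta_h+\eta_h/2$.

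For $0\le h\le H$ and $0\le i\le\ell$, we will define an efficient *reduction* $P_h(i)$. Its input is a claim at level $i$. It has three rounds, each consisting of a Merlin message of fixed length followed by $a_h$ uniform bits from Arthur. Messages may be empty and coins may go unused.

At the end, Arthur either rejects or outputs a claim at level $\max(i-R^h,0)$ and a list of obligations. Merlin *wins* if Arthur does not reject, the output claim is true, and no obligation is violated.

We use the standard operation that *merges* $p$ claims at one level. Take the curve of degree less than $p$ through their points. Merlin sends a polynomial map of degree at most $\ell p$, claimed to be the restriction of that level's map to the curve. Arthur checks it against the $p$ claims and evaluates it at a uniform parameter to obtain a new claim. If some input claim is false, the probability of obtaining a true claim is at most $\ell p/2^\ell$.

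In $P_0(i)$, Merlin states the three values of $F_{i-1}$ from Lemma 2.5. Arthur checks that they yield $\gamma$, and the three claims are merged. The reduction $P_0(0)$ returns its input. These reductions have no obligations.

### 4.2 Collapsing a Block

**Construction 4.1 (Round Collapse).** Let $h\ge1$. Write $a=a_{h-1}$, and drop the subscript $h$ from $m,\tau,\theta,\eta,M,K$. Let $P$ be the sequential composition of $R$ reductions $P_{h-1}$, starting at level $i$. It has $q$ rounds and collects the obligations of its parts.

Let $\mathrm{Ext}:\{0,1\}^{3a}\times U\to\{0,1\}^a$ have error $1/(2q)$. A *seed* is a pair $z=(z',\rho)\in\{0,1\}^{3a}\times\{0,1\}^a$. For each $u\in U$ it defines the challenge
$$z(u)=\mathrm{Ext}(z',u)\oplus\rho.$$
On input $(x,\gamma)$, the reduction $P_h(i)$ runs as follows.

1. Arthur sends uniform directions $y_1,\dots,y_K\in\mathbb F^\ell$.
2. For each $b\in[K]$, Merlin sends a polynomial map $p_b$ of degree at most $\ell$, claimed to be $\lambda\mapsto F_i(x+\lambda y_b)$. Arthur sends a uniform $\lambda_b$ from a fixed set of $2^{\ell-1}$ nonzero field elements, and uniform seeds $z_{b,1},\dots,z_{b,q}$. Put $x_b=x+\lambda_by_b$ and $\gamma_b=p_b(\lambda_b)$.
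3. For each $b\in[K]$ and $u\in U$, Merlin sends a complete transcript of $P$ on $(x_b,\gamma_b)$ with challenges $z_{b,1}(u),\dots,z_{b,q}(u)$. In the same round, the output claims of all these transcripts are merged.

Arthur rejects if some $p_b(0)\ne\gamma$, if some transcript rejects, or if the merge rejects. Otherwise he outputs the merged claim, the obligations of all transcripts, and $q$ new obligations, which we define next.

Call the $|U|$ transcripts with index $b$ a *bundle*. For $j\in[q]$, its *question* is
$$Q_{b,j}=(x_b,z_{b,1},\dots,z_{b,j-1}).$$
This has at most $4aq$ bits. Its *answer* $A_{b,j}$ consists of $\gamma_b$ and Merlin's first $j$ messages in each transcript of the bundle. Set
$$t=\Bigl\lfloor\frac m{100q^2}\Bigr\rfloor,\qquad B=\Bigl\lfloor\frac m{5aq}\Bigr\rfloor\ge\frac m{8aq}.$$
Let $\mathrm{Ext}'$ be an extractor with output length $t$ and error $\eta/8$. Its input is a list of $B$ answers, padded with zeros to length at least $2t$.

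For lists $\vec Q$ and $\vec A$ of $B$ questions and answers, let $\mathcal D(\vec Q,\vec A)$ be the distribution of
$$\bigl(\vec Q,\ w,\ \mathrm{Ext}'(\vec A,u')\bigr).\tag{4.1}$$
Here $u'$ is uniform, and $w$ is a uniform string that brings the total length to $m$. The $j$th new obligation has index $h$. It picks a uniform tuple in $[K]^B$ and samples (4.1) using the round-$j$ questions and answers of those bundles.

The *honest* Merlin sends true restrictions and honest transcripts. By induction, each of his messages is efficiently computable with oracle $F_i$ from the input point and the preceding coins. These messages do not depend on the state. In particular, his answer $A_{b,j}$ is an efficient function of $Q_{b,j}$ with oracle $F_i$.

**Definition (Stretching Maps).** The map $g_{h,i,j}$ sends $(\vec Q,w,u')$ to the string (4.1), with $\vec A$ the honest answers to $\vec Q$. It is *detected* if
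$$\mathbb E[\tau_h\circ g_{h,i,j}]>\theta_h+\eta_h.$$

This map is efficient with oracle $F_i$ and depends on the state only through $m_h$. Its input length is
$$m_h-t+O(\log\ell)\le\Bigl(1-\frac1{200q^2}\Bigr)m_h.\tag{4.2}$$

### 4.3 Completeness and Soundness

For fixed $j$, the questions $Q_{1,j},\dots,Q_{K,j}$ are independent and uniform, whatever Merlin does. We have $B^2/K\le\eta/16$ and $\eta^2K/B^2\ge M/36$. By Lemma 2.4, the tuple average of any fixed $[0,1]$-valued function of $B$ questions is within $\eta/4$ of its expectation, except with negligible probability. We call this the *tuple estimate*.

**Lemma 4.2 (Completeness).** On a true claim, the honest Merlin is never rejected in $P_h(i)$, and the output claim is true. If all maps $g_{h',i',j}$ with $i'\le i$ are detected, then all obligations are met except with negligible probability.

*Proof.* We use induction on $h$. The first statement follows directly from the construction.

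For the second, each individual transcript of $P$ has independent uniform challenges because of the masks $\rho$. Induction and a union bound handle the inherited obligations. For the $j$th new obligation, the mean of $\tau$ is a tuple average of a function with expectation $\mathbb E[\tau\circ g_{h,i,j}]>\theta+\eta$. The tuple estimate shows that this obligation is met. ∎

**Lemma 4.3 (Soundness).** On a false claim, every Merlin wins $P_h(i)$ with negligible probability.

*Proof.* The case $h=0$ follows from the merge bound. Let $h\ge1$. By induction, Merlin wins the interactive composition $P$ on any false claim with probability at most $1/4$.

Except with negligible probability, all claims $(x_b,\gamma_b)$ are false, and the final merge does not turn a false claim into a true one. It therefore suffices to bound the probability of the following event: all these claims are false, every transcript of $P$ is winning, and no new obligation is violated.

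*Step 1: every bundle must jump.* The *value* of a partial transcript of $P$ is Merlin's best winning probability when the remaining challenges are fresh and uniform. A round-$j$ question $Q$ and any answer $A$ specify $|U|$ partial transcripts. Say that $(Q,A)$ *jumps at* the seed $z$ if appending the challenges $z(u)$ raises their average value by more than $1/(2q)$.

Fix $Q$, $A$, and $\rho$. Let $\psi(u,r)$ be the value of transcript $u$ after the challenge $r\oplus\rho$. Then $\mathbb E\psi$ is the average value before the challenge, so (2.1) gives
$$\Pr_z[(Q,A)\text{ jumps at }z]<2^{2a}/2^{3a}=2^{-a}.\tag{4.3}$$

In the event under consideration, each bundle starts with average value at most $1/4$ and ends with value 1. Merlin's messages cannot raise a value, so each bundle jumps in some round. Hence there is a round $j$ in which at least $K/q$ bundles jump.

*Step 2: few answer lists score highly.* Fix any $j$ and the questions $Q_{b,j}$. For a tuple $\vec Q$, let $\mu(\vec Q)$ be the mean of $\tau$ over all strings that begin with $\vec Q$. Call $\vec A$ *high for* $\vec Q$ if
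$$\mathbb E_{\mathcal D(\vec Q,\vec A)}\tau>\mu(\vec Q)+\eta/8.$$
By (2.1), fewer than $2^{2t}$ lists are high for $\vec Q$. This set of lists does not depend on the seeds $z_{b,j}$, which are independent and uniform.

Let $\mathcal B_j$ be the event that some tuple of $B$ distinct bundles has a high answer list that jumps, at those bundles' seeds, in at least $B/(2q)$ positions. We take a union bound over tuples, high lists, and sets of positions. By (4.3),
$$\Pr[\mathcal B_j]\le K^B\cdot2^{2t}\cdot2^B\cdot2^{-aB/(2q)}.$$
Since $m\le8aqB$, we have $2t\le aB/(6q)$. Since $a\ge\ell^2$ and $K$ is polynomial, we have $\log(2K)\le a/(6q)$. Thus $\Pr[\mathcal B_j]\le2^{-aB/(6q)}$, which is negligible. This bound covers all possible answers, so it applies even though Merlin sees every seed before answering.

*Step 3: an obligation is violated.* Except with negligible probability, no event $\mathcal B_j$ occurs. By the tuple estimate and $\mathbb E\tau\le\theta$, we may also assume that the tuple average of $\mu$ is at most $\theta+\eta/4$ for every $j$.

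Take the round $j$ from Step 1. By the Chernoff bound, the fraction of tuples that repeat an index or contain fewer than $B/(2q)$ jumping bundles is at most
$$B^2/K+\exp(-B/(8q))\le\eta/8.$$
Here we used $B/(8q)\ge a^2/(64q^2)\ge\ell$, which holds because the state is long.

On every other tuple, Merlin's answers are not high. The mean of $\tau$ under the $j$th new obligation is therefore at most
$$\theta+\frac\eta4+\frac\eta8+\frac\eta8=\theta+\frac\eta2.$$
That obligation is violated. ∎

## 5 The Dichotomy Theorem

**Theorem 5.1.** Let $v$ be a thin test, $L\in\mathsf{PSPACE}$, and $\epsilon>0$. There are a constant $C$ and polynomial-time protocols such that, for every large $n$, at least one of the following holds.

1. With one advice string of length at most $n^\epsilon$, a protocol constructs the bit $L(x)$ for every $x\in\{0,1\}^n$, with error $2^{-\Omega(n)}$.
2. For some power of two $M\in[n,n^C]$, a protocol with at most $M^\epsilon$ bits of advice constructs a string $y\in\{0,1\}^M$ that escapes $v$. A fixed deterministic algorithm prints $y$ from the same advice in time $2^{M^\epsilon}$.

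Take $k$ from Lemma 2.5, and let $\ell$ be the least power of two that is at least $n^k$. Choose $\delta\le\epsilon/(2k)$ as in Section 4, and put $M_0=\ell^{5/\delta}$. The following process defines the advice. It need not be efficient.

**Construction 5.2 (Shrinking the Distinguisher).** We maintain a state with $\tau_h=v\circ G_h$, where $G_h:\{0,1\}^{m_h}\to\{0,1\}^{M_h}$. Initially $m_h=M_h$, each $G_h$ is the identity, and $\theta_h=1/3$. Stage $s=0,1,\dots$ proceeds as follows.

- **(A)** If the state is not long, stop.
- **(B)** If all stretching maps are detected, set $i_s=\ell$ and stop. Otherwise let $i_s$ be the least level with an undetected map, and choose such a map $g=g_{h,i_s,j}$.
- **(C)** If some output of $\Gamma_{F_{i_s}}$ escapes $v$, stop.
- **(D)** Record $(h,i_s,j)$ and the advice of Lemma 3.2 for $F_{i_s}$. Replace $G_h$ by $G_h\circ g$, replace $m_h$ by the input length of $g$, and add $\eta_h$ to $\theta_h$.

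Step (D) preserves $\mathbb E\tau_h\le\theta_h$ because $g$ is undetected. By (4.2), each index $h$ is updated $O(q^2\log\ell)$ times. This is less than $M_h$, so $\theta_h\le1/2$ throughout.

The full record, including $n$ and the way the process stopped, has length
$$O(q^2\log^2\ell)=O(\ell^{2\delta/3}\log^2\ell)\le\ell^\delta.\tag{5.1}$$
Given the record, each map $G_h$ at the start of stage $s$ is efficiently computable with the oracles $F_{i_r}$ for $r<s$.

A *stage-$s$ claim* is a claim at level $i_s$. Let $P^{(s)}$ be $P_0(i_s)$ followed by $P_H(i_s-1)$, using the state at the start of stage $s$. If $i_s=0$, let $P^{(s)}$ return its input. Since $R^H\ge\ell$, the output claim is at level 0, where Arthur can check it directly.

Lemma 4.3 gives the soundness of $P^{(s)}$. Every stretching map below level $i_s$ is detected, so Lemma 4.2 gives its completeness.

**Lemma 5.3 (Verification Lemma).** Given the record, an efficient constant-round protocol verifies any polynomial-size list of stage claims with negligible error.

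*Proof.* Each step below is performed for all stages in parallel.

1. Arthur performs the evaluator setup for every stage $r$ that reached step (D).
2. Merlin sends all the tables. The entries of table $r$ are added to the list as stage-$r$ claims.
3. For every stage-$s$ claim in the list, they run $P^{(s)}$. Arthur checks the resulting level-0 claim.
4. For every resulting obligation, with index $h$, Arthur draws $\ell(16/\eta_h)^2$ samples from its distribution.
5. For an obligation from $P^{(s)}$, Merlin supplies the oracle values needed to compute the stage-$s$ map $G_h$ on these samples. Each is a value of some $F_{i_r}$ with $r<s$. Arthur checks it with evaluator $r$.
6. By Lemma 2.1, Arthur checks the average of $v$ on the computed strings. He accepts an average of at least $\theta_h+11\eta_h/16$ and rejects one of at most $\theta_h+9\eta_h/16$, where $\theta_h$ is taken at stage $s$.

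The values in step 5 are not added to the list. Thus there is no recursion, and the total cost is polynomial.

Except with negligible probability, all setups are good and each sample average of $\tau_h$ in step 4 is within $\eta_h/16$ of its mean. Completeness now follows from Lemmas 3.2 and 4.2.

For soundness, suppose the list contains a false claim after step 2. Choose one whose stage $s$ is least. All tables of stages $r<s$ are then correct. By Lemma 4.3, except with negligible probability, either Arthur rejects in step 3 or the run of $P^{(s)}$ on this claim produces a violated obligation.

That obligation uses only evaluators $r<s$. If Merlin supplies a wrong oracle value for it, Lemma 3.2 shows that step 5 rejects. Otherwise the computed strings are correct, their average is at most $\theta_h+9\eta_h/16$, and step 6 rejects. Each of these conclusions fails with negligible probability. ∎

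*Proof of Theorem 5.1.* If the process stops at (B), Lemma 5.3 verifies values of $F_\ell$. By Lemma 2.5 and (5.1), the first alternative holds.

Suppose it stops at (A), with $m_h<a_{h-1}^3$. Since $\mathbb E\tau_h\le1/2$, some $y=G_h(\sigma)$ escapes $v$. The record and $\sigma$ together take at most $a_{h-1}^4\le M_h^\delta$ bits.

Suppose it stops at (C). Then some $y=\Gamma_{F_{i_s}}(\sigma,u)$ escapes $v$. The record and $(\sigma,u)$ together take at most $\ell^5=M_0^\delta$ bits.

In both cases, Merlin supplies the oracle values needed to compute $y$ from the advice. These are stage claims, so Arthur verifies them by Lemma 5.3. A deterministic algorithm can instead compute them in time $2^{O(\ell)}$. The second alternative holds. ∎

## 6 Applications

### 6.1 Explicit Constructions

**Theorem 6.1.** For every thin test $v$ and every $\epsilon>0$, there are a constant $C$ and a polynomial-time protocol with the following property. For every large power of two $N$, there is a power of two $M\in[N,N^C]$ such that the protocol, given $M^\epsilon$ bits of advice, constructs a string of length $M$ that escapes $v$.

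*Proof.* Promise problems in $\mathsf{AM}$ and $\mathsf{QAM}$ can be decided in polynomial space [MW05]. Hence some $W\in\mathsf{PSPACE}$ contains every $y$ with $v(y)\ge2/3$ and no $y$ with $v(y)\le1/3$. Let $y_N$ be the first string of length $N$ outside $W$. It exists because $v$ is thin, and it escapes $v$.

Define $L\in\mathsf{PSPACE}$ as follows. On an input of length $N$, the first $\log N$ bits select a bit of $y_N$, and that bit is the answer. Apply Theorem 5.1 with $\epsilon/2$.

In the first alternative, construct all bits of $y_N$ in parallel. The second alternative gives an escaping string directly. One more advice bit says which alternative holds. ∎

**Corollary 6.2.** Suppose $\Pi\in\mathsf{coAM}$ contains at least $3/4$ of the strings of every large length. For every $\epsilon>0$, a polynomial-time protocol with $M^\epsilon$ bits of advice constructs an element of $\Pi\cap\{0,1\}^M$ for infinitely many $M$.

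*Proof.* An $\mathsf{AM}$ protocol for the complement of $\Pi$ with error $1/12$ defines a thin test. Every escaping string lies in $\Pi$. ∎

### 6.2 Classical Circuit Complexity

**Theorem 6.3.** For all $\epsilon>0$ and $\alpha<1$, there are a language $L\in(\mathsf{AME}\cap\mathsf{coAME})/2^{\epsilon n}$ and a constant $C$ with the following property. For every large $k$, there is $n\in[k,Ck]$ at which $L$ requires circuits of size greater than
$$s(n)=\frac{2^n}{n}\Bigl(1+\frac{\alpha\log n}{n}\Bigr).$$

*Proof.* We may assume that $\alpha$ is rational. For $|y|=2^n$, let $v(y)=1$ if $y$ is the truth table of a circuit of size at most $s(n)$, and let $v(y)=0$ otherwise. This is a classical test.

By Lutz's counting bound [Lut92], the number of such truth tables is at most $(48e\,s(n))^{s(n)}$. The logarithm of this number is
$$2^n-(1-\alpha-o(1))\frac{2^n\log n}{n},$$
so $v$ is thin.

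At each length $2^n$ supplied by Theorem 6.1, fix one advice string, and let the constructed string be the truth table of $L$. Let $L$ be empty at the other lengths, which an advice bit identifies. To verify membership or nonmembership, Arthur constructs the table and reads one bit. ∎

### 6.3 Quantum Circuit Complexity

Fix a standard finite universal gate set. A circuit has *quantum advice* if its work qubits may start in any state that is independent of the input.

**Theorem 6.4.** There is $c>0$ such that, for every $\epsilon>0$, some language in $(\mathsf{QAME}\cap\mathsf{coQAME})/2^{\epsilon n}$ requires bounded-error quantum circuits of size greater than $c2^n/n$, even with quantum advice. For some constant $C$, the bound holds at a length in every interval $[k,Ck]$ with $k$ large.

*Proof.* Let $M=2^n$. For small $c$, a circuit with $cM/n$ gates, together with the state of the work qubits it touches, fits in $\lfloor M/100\rfloor$ qubits. Given $y\in\{0,1\}^M$ and such a witness, a verifier measures the circuit description, runs the circuit on a uniform $x$, and accepts if the output is $y_x$. Invalid descriptions give output 0.

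The acceptance operator has the form
$$\frac I2+\frac1{2M}\sum_x(-1)^{y_x}O_x,$$
where the $O_x$ are Hermitian, have norm at most 1, and do not depend on $y$. In dimension $d$, the matrix Rademacher bound [Tro12] gives
$$\Pr_y\Bigl[\lambda_{\max}\Bigl(\sum_x(-1)^{y_x}O_x\Bigr)\ge r\Bigr]\le d\,e^{-r^2/(2M)}.$$
Take $r=M/5$. The fraction of strings $y$ that can be accepted with probability at least $3/5$ is then at most $2^{M/100}e^{-M/50}=o(1)$.

Truth tables of small circuits can be accepted with probability at least $2/3$. A constant number of repetitions therefore gives a thin quantum test that no such truth table escapes. Apply Theorem 6.1 as in the preceding proof. ∎

### 6.4 A Gap Theorem for AM

**Theorem 6.5.** At least one of the following holds.

1. $\mathsf{EXP}\subseteq\mathsf{AM}/n^\epsilon$ for every $\epsilon>0$.
2. For every $L\in\mathsf{AM}$ and $\beta>0$, there is $L'\in\mathsf{NTIME}(2^{n^\beta})$ containing $L$ with the following property. Every $W\in\mathsf{AM}$ that is disjoint from $L$ is also disjoint from $L'$ at infinitely many lengths.

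*Proof.* Suppose statement 2 fails for $L$ and a rational $\beta$. Take an $\mathsf{AM}$ protocol for $L$ with $n^k$ coins, perfect completeness, and soundness error $2^{-2n}$.

Call a string in $\{0,1\}^{n^k}$ *simple* if a fixed universal machine prints it within $2^{n^{\beta/2}}$ steps from a program of length at most $n^{\beta/2}$. Let $L'$ consist of the inputs on which Merlin has an accepting reply to every simple string. Then $L\subseteq L'\in\mathsf{NTIME}(2^{n^\beta})$. By assumption, some $W\in\mathsf{AM}$ is disjoint from $L$ and meets $L'$ at every large length.

For $|y|=M$, put $n=\lfloor M^{1/k}\rfloor$. Let $y\in S$ if, for some $x\in W$ of length $n$, Merlin has an accepting reply to the first $n^k$ bits of $y$. Then $S\in\mathsf{AM}$. Its density is at most $2^n\cdot2^{-2n}$, because $W$ is disjoint from $L$. A protocol for $S$ with error $1/10$ therefore defines a thin test $v$.

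Fix any $\epsilon\in(0,\beta/(2k))$. For large $M$, suppose a fixed algorithm prints $y\in\{0,1\}^M$ from $M^\epsilon$ bits in time $2^{M^\epsilon}$. Then the first $n^k$ bits of $y$ are simple. Since $W$ meets $L'$ at length $n$, we have $y\in S$, so $y$ does not escape $v$. This excludes the second alternative of Theorem 5.1, and hence $\mathsf{PSPACE}\subseteq\mathsf{AM}/n^\epsilon$.

It remains to show that $\mathsf{EXP}=\mathsf{PSPACE}$. Fix a one-tape exponential-time machine and an input. Let $f$ map a position in the computation tableau to the bit stored there. For a suitable polynomially large $\ell$, the multilinear extension $F$ of $f$ has at most $\ell$ variables and is computable in time $2^{O(\ell)}$.

Pad $F$ to the shape used in Section 3, and take $M_0\ge\ell^{5/\epsilon}$. Every output of $\Gamma_F$ is computable from $O(\ell^4)$ bits in time $2^{O(\ell)}$, so none escapes $v$. By Lemma 3.2, some polynomial-length string, consisting of the advice, a good setup, and its table, lets a protocol verify the values of $f$.

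A polynomial-space machine tries all strings of this length. Each string defines a candidate tableau: a bit is 1 when the optimal acceptance probability for the value 1 exceeds $1/2$. The machine checks the initial row and every local transition. It reads the answer from the first candidate that passes. ∎

A *refuter* is a nondeterministic polynomial-time machine that, on input $1^n$, has an accepting path and prints a string of length $n$ on each accepting path. It *succeeds* at $n$ against $L$ and $L'$ if every printed string lies in their symmetric difference.

**Corollary 6.6.** Suppose $\mathsf{EXP}\not\subseteq\mathsf{AM}/n^\epsilon$ for some $\epsilon>0$, and let $\beta>0$.

1. Every language in $\mathsf{AM}\cap\mathsf{coAM}$ agrees with a language in $\mathsf{NTIME}(2^{n^\beta})$ at infinitely many lengths.
2. For every $L\in\mathsf{AM}$, there is $L'\in\mathsf{NTIME}(2^{n^\beta})$ such that every refuter fails against $L$ and $L'$ at infinitely many lengths.

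*Proof.* For part 1, take $W$ in Theorem 6.5 to be the complement of the language. For part 2, suppose a refuter succeeded at all large lengths. Its outputs at those lengths would form an $\mathsf{NP}$ set $W\subseteq L'\setminus L$ that meets every large length, contradicting Theorem 6.5. ∎

## 7 Conclusion

Arthur–Merlin protocols with short advice can construct hard truth tables in polynomial time. The advice records a seed and the few stages at which a distinguisher can be shortened. Between those stages, the distinguisher itself keeps the collapsed interactive proof sound.

Three questions remain. The first asks whether the record can be removed from the gap theorem.

**Question 7.1.** Does the conclusion of Corollary 6.6 follow from $\mathsf{EXP}\ne\mathsf{AM}$?

Each of our $H$ nested collapses has polynomial cost, so we keep $H$ constant. This is why the advice is longer than in [CLL25].

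**Question 7.2.** Does $\mathsf{AME}/2^{n^\epsilon}$ require circuits of size $2^n/n$?

Our soundness proofs depend on Arthur's coins being drawn before Merlin answers. They do not address the following version of a question of Ren and Williams [RW26].

**Question 7.3.** Does Merlin–Arthur exponential time with $2^{\epsilon n}$ bits of advice require circuits of size $2^n/n$?
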